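# The generic Torelli problem for elliptic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the degree of the period map for non-isotrivial elliptic surfaces with a section, for every base genus and every Euler number. If $p_g\ge2$, a very general such surface is determined by its rational Hodge structure, even without the polarization. If $p_g=q=1$, the period map has degree $121576$, and the period-preserving involution conjectured by Engel, Greer and Ward does not exist.

## 1. Introduction

A *Jacobian elliptic surface* is a relatively minimal complex projective elliptic surface $\pi:X\to C$ with a section and with $d=\chi(\mathcal O_X)\ge1$. Its *type* is $(g,d)$, where $g$ is the genus of $C$. Let $H(X)\subset H^2(X,\mathbb Q)$ be the orthogonal complement of the section and a fibre. Its Hodge numbers are
$$h^{2,0}=p_g=g+d-1,\qquad h^{1,1}=N:=10d+2g-2 .$$
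Let $F_{g,d}$ be the moduli space of such surfaces with nonconstant $j$-invariant. It is irreducible of dimension $N$ (§2).

**Known results.** Infinitesimal Torelli holds on $F_{g,d}$ when $|K_X|$ has no base points, by Saito [Sa] and Kloosterman [Kl]. For the case with base points see [Ik], [EGW] and [SB3]. Less is known about whether the periods determine the surface.

* For type $(0,2)$ they do, by the Torelli theorem for K3 surfaces.
* Chakiris [Ch] proved generic Torelli for $g=0$, $d\ge3$. Cox and Donagi [CD] showed that the first-order variational Torelli theorem fails there.
* Shepherd-Barron [SB1] proved generic Torelli for $d\ge4$ and $g\le4d$. If also $g\ge2$, he proved it for polarized rational Hodge structures [SB2].
* For type $(1,1)$, Engel, Greer and Ward [EGW] proved that the period map is dominant of degree greater than one. They conjectured that there is a birational involution that preserves periods and exchanges the $j$-invariants of the base and of the canonical fibre.

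**New results.**

**Theorem A.** *Suppose $g+d-1\ge2$, and let $X\in F_{g,d}$ be very general. Let $X'$ be any Jacobian elliptic surface. If $H^2(X,\mathbb Q)$ and $H^2(X',\mathbb Q)$ are isomorphic Hodge structures, then $X\cong X'$ as Jacobian elliptic surfaces.*

**Theorem B.** *The period map $F_{1,1}\to\mathbb D/O(II_{2,10})$ has degree $121576$.*

**Theorem C.** *No birational self-map of $F_{1,1}$ preserves periods and exchanges the $j$-invariants of the base curve and the canonical fibre. Thus the conjecture of Engel, Greer and Ward is false.*

Together with the K3 case, this settles generic Torelli for every $F_{g,d}$:

| Type | Period map |
|---|---|
| $(0,1)$ | constant |
| $(1,1)$ | degree $121576$ |
| all others | degree $1$ onto its image |

We make no claim when $X$ itself is isotrivial. There is also a consequence for surfaces without a section.

**Corollary D.** *Let $S,S'$ be relatively minimal compact Kähler elliptic surfaces without multiple fibres. Suppose that the Jacobian of $S$ is very general in $F_{g,d}$, with $p_g\ge2$. If there is a Hodge isometry $H^2(S,\mathbb Z)\to H^2(S',\mathbb Z)$ preserving the fibre class, then $S\cong S'$.*

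**Method.** Shepherd-Barron discovered that moving one critical value of the $j$-map changes the periods with rank one. His bounds come from recovering $C$ by quadratic interpolation. We instead follow the rank one directions globally, in the spirit of Voisin's use of Schiffer variations [Vo]. The monodromy of the Hodge structure detects which collisions of critical values pinch the base curve, and we show that this information determines the surface.

For Theorems B and C we show that the base ideal of the period map is monomial, up to integral closure, in theta coordinates. Its degree is then the volume of a polytope.

## 2. Simple surfaces and matching arcs

### 2.1. Critical values

Write $X$ as $y^2=x^3+Ax+B$, with $A\in H^0(L^4)$, $B\in H^0(L^6)$ and $\deg L=d$. Put
$$\Delta=4A^3+27B^2,\qquad J=4A^3/\Delta,\qquad \delta=3B\,dA-2A\,dB\in H^0(K_C\otimes L^{10}).$$
Then $dJ=108A^2B\delta/\Delta^2$. If $J$ is nonconstant, $Z=\operatorname{div}\delta$ has degree $N$. Away from $Z$, the zeros of $A$, $B$ and $\Delta$ are simple and distinct.

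Let $\Sigma=\mathbb C\setminus\{0,1\}$. Call $X$ *simple* if $J(Z)\cap\Sigma$ has $N$ elements. We then write $Z=a_1+\dots+a_N$ and $u_i=J(a_i)$. The fibre over $a_i$ is smooth: otherwise $A,B$ would vanish there to orders $2,3$, and $\delta$ would have a multiple zero. So a simple surface has only nodal singular fibres. Its map $J$ has degree $n=12d$, has all ramification indices equal to $3,2,1$ over $0,1,\infty$ respectively, and has one simple ramification point over each $u_i$.

Any $X\in F_{g,d}$ is determined up to finitely many choices by $J(Z)\cap\Sigma$. Indeed, $J$ has bounded degree and is unramified outside $J(Z)\cup\{0,1,\infty\}$. Given $J$, the surface is determined up to a quadratic twist unramified outside the preimage of that set. So the non-simple locus has dimension less than $N$.

On the other hand, Riemann–Roch applied to the data $(C,L,A,B)$ shows that every component of $F_{g,d}$ has dimension at least
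$$(3g-3)+(g-1)+(10d+2-2g)=N.$$
Hence the simple surfaces form a dense open subset.

Let $\mathcal H$ be the space of simple surfaces of type $(g,d)$ with a numbering of $Z$. Let $U\subset\Sigma^N$ be the complement of the diagonals. By Riemann's existence theorem, $u:\mathcal H\to U$ is a finite covering. We can therefore transport simple surfaces along paths in $U$.

### 2.2. Signed monodromy

Fix a family of elliptic curves $\mathcal E\to\Sigma$ with $J(\mathcal E_x)=x$. For $x\ne u_1,\dots,u_N$, consider the pairs consisting of a point $c\in J^{-1}(x)$ and an isomorphism $\mathcal E_x\cong X_c$. They form a set $\{\pm e_1,\dots,\pm e_n\}$. This gives a representation $\rho$ of $\pi_1(\Sigma\setminus\{u_i\})$ by signed permutations, and $\rho$ determines $X$. Forgetting signs, which we denote by a bar, gives the monodromy of $J$.

A *meridian* is a loop that follows a path to one of the $u_i$, circles it, and returns. It acts as a *reflection* $e_a\leftrightarrow\pm e_b$ of the Weyl group $W(D_n)$. Conversely, a representation that sends meridians to reflections and has the required local monodromy at $0,1,\infty$ defines a disjoint union of simple surfaces.

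**Lemma 2.1.** *The image of $\bar\rho$ is $S_n$. All reflections are conjugate under the image of $\rho$.*

*Proof.* The orbits of the normal subgroup generated by the meridians define an intermediate cover of $\mathbb P^1$ branched only over $0$ and $1$. Its two local monodromies are mutually inverse, with orders dividing $3$ and $2$. So this cover is trivial. A transitive group generated by transpositions is $S_n$.

At $1$ the monodromy of $\mathcal E$ has square $-1$, whereas $X$ has smooth fibres over $J^{-1}(1)$. So a loop about $1$ acts on a suitable pair of sheets by $e_a\mapsto e_b\mapsto-e_a$. This exchanges the two reflections with support $\{a,b\}$. ∎

### 2.3. Pairs

An *arc* is an embedded path in $\Sigma$ joining two of the $u_i$ and avoiding the others. A thin disc $D$ around it contains two standard meridians. Call the arc *matching* if they act by the same reflection $t$. Its endpoints, say $u_1,u_2$, then form a *pair*.

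In this case $J^{-1}(D)$ consists of discs and one annulus, whose core we call $\gamma$. Since $\rho(\partial D)=1$, we can erase the pair. The result is a disjoint union $X_0\to C_0$ of one or two simple surfaces, where $C_0$ is obtained by cutting $C$ along $\gamma$ and capping. We write $X=(X_0,t)$. Conversely, we can insert a pair with any reflection $t$.

We may shrink $D$ and carry it along any path avoiding $u_3,\dots,u_N$. This leaves $X_0$ unchanged and transports $t$ by the monodromy of $X_0$. The device goes back to Clebsch and Hurwitz.

The $n$ sheets of $C_0$ fall into one or two *blocks*, one for each component. Each block has at least $12$ elements and meets the support of $\bar t$. Let $\mathcal T$ be the set of transpositions within blocks. By Lemma 2.1,

> **(2.1)** the meridians of $u_3,\dots,u_N$ act as exactly the elements of $\mathcal T$, and these generate the monodromy group of $C_0$.

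Suppose the pair has been carried next to $u_j$, whose local meridian acts by $s$. Join $u_1$ to $u_2$ by a second arc, the *detour*, which together with the first encircles $u_j$. Its reflections are $t$ and $sts$, up to simultaneous conjugation. Two reflections commute exactly when their underlying transpositions do. Therefore

> **(2.2)** the detour is matching if and only if $\bar s$ and $\bar t$ commute.

The next proposition refines Seiler's theorem on deformation equivalence (see [FM, Ch. I]). We use the following consequence of a theorem of Lewis and Reiner [LR, Cor. 1.4]: *in a finite real reflection group of rank $n$, any sequence of more than $n$ reflections can be transformed, by the moves $(s,t)\mapsto(sts,s)$ on adjacent entries and their inverses, into a sequence with two equal adjacent entries.*

**Proposition 2.2.** *$F_{g,d}$ is irreducible. If $(g,d)\ne(0,1)$, then $\mathcal H$ is connected, every simple surface has a matching arc, and the curves $\gamma$ of its matching arcs generate $H_1(C,\mathbb Z)$.*

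*Proof.* We first construct one surface with the last two properties. For $g=0$ and $d\ge2$, join surfaces of types $(0,1)$ and $(0,d-1)$ by a pair. For $g\ge1$, take a surface of type $(0,d)$ and insert, next to one critical value, $g$ pairs with the same reflection as that value. The $2g$ consecutive arcs joining these $2g+1$ points are matching, and their curves form a basis of $H_1(C,\mathbb Z)$. Both properties are preserved by transport.

Next we show by induction on $N$ that $\mathcal H/S_N$ is connected. If $g\le2d$, then $L^4$ and $L^6$ are nonspecial, so the data $(C,L,A,B)$ form an irreducible family.

If $g>2d$, then $N>n$. The moves above are changes of the system of meridians, so every simple $X$ has a matching arc. Write $X=(X_0,t)$. If $X_0$ is disconnected, one of its components has a base of positive genus. By induction and the example, that component has a matching arc with nonseparating $\gamma$, and hence so does $X$. We may thus assume that $X_0$ is connected, of type $(g-1,d)$. All such $(X_0,t)$ lie in one component, by induction and Lemma 2.1.

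It remains to realize all renumberings. The half twist along the arc of a pair $u_1,u_2$ preserves $\rho$ and exchanges $1$ and $2$. For $j\ge3$, use (2.1) to carry the pair next to $u_j$ so that $\bar s$ and $\bar t$ do not commute. Then $(st)^3=1$. So the cube of the half twist exchanging $u_2$ and $u_j$ preserves $\rho$. These transpositions generate $S_N$. ∎

### 2.4. Cohomology detects matching arcs

Some power of any loop in $U$ based at $u(X)$ transports $X$ to itself. It then acts on $H(X)$, by an operator defined up to sign. Say that the loop *has infinite order for $X$* if this operator has infinite order.

**Lemma 2.3.**

1. *The full twist along an arc has infinite order for $X$ if and only if the arc is matching.*
2. *A loop that carries a pair around a small circle about $\infty$ has infinite order for $X$.*

*Proof.* Put $V=R^1\pi_*\mathbb Q$, so that $H(X)=H^1(C,V)$. Let $T$ be the monodromy of a power of the twist that returns $X$ to itself. The surface does not change outside $J^{-1}(D)$. So the image of $T-1$ lies in the image of $H^1_c(J^{-1}(D),V)$.

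If the arc is not matching, $J^{-1}(D)$ consists of discs, and possibly an annulus on which $V$ has monodromy $-1$. Then $H^1_c(J^{-1}(D),V)=0$, and $T=1$.

If the arc is matching, $V$ is constant on the annulus, and the full twist lifts to the square of the Dehn twist along $\gamma$. Let $r:H^1(C,V)\to H^1(\gamma,V)$ be restriction and $r^*$ its Poincaré dual. By the Picard–Lefschetz formula, the $k$-th power of the twist acts as $1\pm2k\,r^*r$.

The cokernel of $r$ embeds in $H^2_c(C\setminus\gamma,V)$, which is the sum of the monodromy coinvariants of the components of $X_0$. These vanish because each component has nonconstant $J$. Thus $r$ is surjective, $r^*$ is injective, and $r^*r\ne0$. This proves (1).

For (2), a power of the loop acts on the quotient $H^1(\gamma,V)\cong H^1(\mathcal E_x,\mathbb Q)$ of $H(X)$. Up to sign, the action is the same power of the monodromy of $\mathcal E$ at $\infty$, which has infinite order. ∎

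## 3. The derivative of the period map

Put $W=H^{2,0}(X)=H^0(K_C\otimes L)$. Let $\theta$ be the derivative of the period map of $H(X)$, with values in $\operatorname{Hom}(W,H^{1,1})$. Let $\varepsilon_i\in W^*$ be evaluation at $a_i$ in a local trivialization. The formula for $\theta$ below is due to Shepherd-Barron [SB1, SB3]. We include a short proof.

**Proposition 3.1.** *Let $p_g\ge1$. On a dense Zariski open subset of $\mathcal H$, any $p_g$ of the $\varepsilon_i$ are linearly independent, and*
$$\theta=\sum_{i=1}^N du_i\otimes\varepsilon_i\otimes\eta_i$$
*for a basis $\eta_1,\dots,\eta_N$ of $H^{1,1}$.*

*Proof.* Since $N>\deg(K_C\otimes L)$, the $\varepsilon_i$ span $W^*$. So some $p_g$ of them are independent on a nonempty open set. As $\mathcal H$ is irreducible and carries an action of $S_N$, the same holds for every choice of $p_g$ indices.

Over a small disc $D_i$ about $a_i$, write the fibres as $\mathbb C/(\mathbb Z+\tau\mathbb Z)$ with $\tau=\tau_i+z^2$. The nearby surfaces $X_s$, for $s\in\mathbb C^N$, are obtained by replacing this with $\tau=\tau_i+s_i+z^2$ and keeping the rest of the surface. Each $s_i$ is a local coordinate equivalent to $u_i$.

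Extend $\omega,\omega'\in W$ to holomorphic families. In real coordinates $\xi_1,\xi_2$ on the fibres over $D_k$,
$$\omega_s=h\,dz\wedge(d\xi_1+\tau\,d\xi_2).$$
Choose primitives $P,Q$ with $dP=h\,dz$ and $dQ=(\tau-\tau_k)\,dP$. Define $P',Q'$ likewise for $\omega'_{s'}$.

Identify $X_s$ and $X_{s'}$ by a diffeomorphism that is the identity outside the discs and preserves $\xi_1,\xi_2$. Outside the discs $\omega_s\wedge\omega'_{s'}=0$, so Stokes' theorem gives
$$(\omega_s,\omega'_{s'})=\pm\sum_k\oint_{\partial D_k}(P\,dQ'-Q\,dP').$$

Differentiate in $s_i$ and $s'_j$ at $0$. On the boundary circles $\tau$ is held fixed, so $\partial z/\partial s_i=-1/(2z)$ on $\partial D_i$. On $\partial D_k$ we obtain
$$\dot P=c/z+\text{holomorphic},\qquad \dot Q=\text{const}-cz+O(z^3),\qquad c=-\delta_{ik}\,h(0)/2.$$
The residue of $\dot P\,d\dot Q'-\dot Q\,d\dot P'$ is $-2cc'$. Hence, up to a nonzero constant,
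$$\big(\theta(\partial_i)\omega,\ \theta(\partial_j)\omega'\big)=\delta_{ij}\,\varepsilon_i(\omega)\,\varepsilon_i(\omega').$$

Choose $\omega$ with all $\varepsilon_i(\omega)\neq0$, and put $\eta_i=\theta(\partial_i)\omega/\varepsilon_i(\omega)$. These $N$ vectors are orthogonal and non-isotropic, so they form a basis. For any $\omega'$, the vector $\theta(\partial_j)\omega'-\varepsilon_j(\omega')\eta_j$ is orthogonal to this basis and therefore vanishes. ∎

**Corollary 3.2.** *If $p_g\ge1$ and $X$ is very general, every endomorphism of the Hodge structure $H(X)$ is a rational scalar.*

*Proof.* At a very general point, an endomorphism $\sigma$ stays of Hodge type nearby, so it commutes with $\theta$. Thus $\sigma\eta_i=c_i\eta_i$ and $\varepsilon_i\circ\sigma=c_i\varepsilon_i$ for some $c_i\in\mathbb C$. Any $p_g$ of the $N>p_g$ vectors $\varepsilon_i$ are independent, so all the $c_i$ are equal. Their common value is real because $H^{1,1}$ is defined over $\mathbb R$. Hence $\sigma$ is the same scalar on $H^{2,0}$, $H^{1,1}$ and $H^{0,2}$. ∎

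## 4. Reconstruction

**Proposition 4.1.** *Let $p_g\ge2$. Let $Y$ be a smooth irreducible variety carrying two families $X_y,X'_y$ of surfaces in $F_{g,d}$, with isomorphic variations of rational Hodge structure $H(X_y)\cong H(X'_y)$. If the first family dominates $F_{g,d}$, then $X_y\cong X'_y$ for general $y$.*

*Proof.* We freely shrink $Y$ and pass to finite étale covers.

**Step 1: the critical values correspond one by one.** By Proposition 3.1 the period map on $Y$ has generic rank $N$. So the second family also dominates $F_{g,d}$. We may assume that both families are given by submersions into the open subset of $\mathcal H$ in that proposition.

The rank of $\theta(v)$ is the dimension of the span of those $\varepsilon_i$ with $du_i(v)\ne0$. Since $p_g\ge2$, the $\varepsilon_i$ are pairwise independent. So $\theta(v)$ has rank at most one exactly when at most one $du_i(v)$ is nonzero. Thus $\theta$ determines the lines $\mathbb C\,du_i$. After renumbering, $du_i\wedge du'_i=0$ for all $i$.

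The image of $(u_i,u_i')$ is therefore dense in an irreducible closed curve in $\Sigma^2$. Remove its singular points and the ramification points of its two projections $\mathrm{pr},\mathrm{pr}'$, and call the result $R_i$. Let $\Omega\subset\prod R_i$ be the open set on which both projections land in $U$.

The map $Y\to\Omega$ is dominant, so the image of $\pi_1(Y)$ has finite index in $\pi_1(\Omega)$. Loops in $Y$ have conjugate monodromy in the two families. Fix $y$, with image $(r_1,\dots,r_N)\in\Omega$, and put $X=X_y$ and $X'=X'_y$. We conclude:

> **(∗)** For every loop $\beta$ in $\Omega$, the loop $\mathrm{pr}(\beta)$ has infinite order for $X$ if and only if $\mathrm{pr}'(\beta)$ has infinite order for $X'$.

This property persists when we transport $X$ and $X'$ along a path in $\Omega$.

Let $K_0\subset\mathbb C$ be a countable algebraically closed field over which the $R_i$ are defined. Choose $y$ so that $u_1,\dots,u_N$ are algebraically independent over $K_0$. Such $y$ are Zariski dense, so it suffices to show that $X$ and $X'$ are the same point of $\mathcal H$.

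**Step 2: a common pair.** By Proposition 2.2, $X$ has a matching arc, say from $u_1$ to $u_2$. After a perturbation it lifts to a path in $R_1$ from $r_1$ to a point $r^*$, along which $\mathrm{pr}'$ avoids $u_2',\dots,u_N'$ before the endpoint. Move $r_1$ along this path until it is close to $r^*$.

The point $r^*$ is algebraic over $K_0(u_2)$, so $\mathrm{pr}'(r^*)\ne u'_j$ for $j\ge3$. Let $r_1$ circle $r^*$. For $X$ this loop is the full twist along a matching arc. If $\mathrm{pr}'(r^*)\ne u_2'$, the corresponding loop for $X'$ is contractible in $U$, contradicting (∗) and Lemma 2.3.

Hence $r^*=r_2$. This point is generic over $K_0$ on both curves, so $R_1=R_2=:R$. By (∗), both projections of the short arc from $r_1$ to $r_2$ are matching.

We now have pairs for both surfaces, and we can carry them together along paths in $R$. Let $\Lambda,\Lambda'$ be the sets of sheets of $C_0,C_0'$ at the pairs. From now on $t,t'$ denote the underlying transpositions.

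**Step 3: $R$ is the graph of a Möbius transformation.** Fix $j\ge3$ and a point $r^*\in R$ with $\mathrm{pr}(r^*)=u_j$. Let $\ell$ be a general path in $R$ from the pair to $r^*$. It defines a meridian of $u_j$, acting on $\Lambda$ by a transposition $s_\ell$.

Carry the pair along $\ell$, and consider the detour around $r^*$. By (∗) and Lemma 2.3, its two projections are either both matching or both not matching.

Suppose $r^*\ne r_j$. By algebraic independence, $\mathrm{pr}'(r^*)$ is none of $u_3',\dots,u_N'$. For $X'$ the detour is then isotopic to the short arc, so it is matching. By (2.2), $s_\ell$ commutes with $t$, for every choice of $\ell$.

However, $\mathrm{pr}$ is an unramified covering near $u_3,\dots,u_N$, so their meridians lift to closed loops in $R$. Prefixing such loops to $\ell$ keeps its endpoint. By (2.1), this can change $s_\ell$ into any transposition in its block. Some of these do not commute with $t$, a contradiction.

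Thus $r_j$ is the only point of $R$ over $u_j$. So $R_j=R$, and $\mathrm{pr}$ has degree one. By symmetry, so does $\mathrm{pr}'$. There is therefore a single Möbius transformation $f$ with $u_i'=f(u_i)$ for all $i$.

Let $\Pi$ be the fundamental group of $(\Sigma\cap f^{-1}\Sigma)\setminus\{u_3,\dots,u_N\}$. It acts on $\Lambda$ and, through $f$, on $\Lambda'$. Let $G,G'$ be its two images. Write $s_m,s_m'$ for the actions of a meridian $m$ of one of $u_3,\dots,u_N$. The detour argument with $r^*=r_j$ gives
$$s_mt=ts_m\iff s'_mt'=t's'_m.\tag{4.1}$$

**Step 4: the covers agree.** A transposition $(ab)$ of $\Lambda$ is determined by the set of elements of $\mathcal T$ with which it fails to commute. Indeed, $a$ and $b$ are the only points moved by at least three of those elements.

Let $\kappa\in\Pi$ act trivially on $\Lambda'$. Apply (4.1) to $m$ and to $\kappa^{-1}m\kappa$. This shows that $t$ and $\kappa t\kappa^{-1}$ commute with the same elements of $\mathcal T$, so they are equal.

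The image of $\ker(\Pi\to G')$ in $G$ is thus a normal subgroup that centralizes $t$. It then centralizes all $G$-conjugates of $t$. These generate the full symmetric group on $\Lambda$, so the subgroup is trivial. By symmetry, the two actions of $\Pi$ have the same kernel. We obtain an isomorphism $G\to G'$ sending each $s_m$ to $s'_m$, and hence $\mathcal T$ onto $\mathcal T'$.

The points of $\Lambda$ correspond to the maximal sets of more than three pairwise noncommuting elements of $\mathcal T$: a point corresponds to the elements that move it. So there is a $\Pi$-equivariant bijection $\Lambda\to\Lambda'$. By (4.1) it takes $t$ to $t'$. We may therefore identify $C'$ with $C$ so that $J'=f\circ J$.

**Step 5: $f$ is the identity.** The ramification indices force $f(0)=0$ and $f(1)=1$. Suppose $f(\infty)\ne\infty$. Then $f(\infty)$ is a point of $\Sigma$ different from all $u_j'$.

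Carry the pair close to $\infty$. Then move it so that its image under $f$ is translated rigidly around a small circle centred at $f(\infty)$. For $X'$ this loop is contractible in $U$. For $X$ it has infinite order, by Lemma 2.3(2). This contradicts (∗). So $f$ is the identity and $J'=J$.

**Step 6: there is no twist.** Now $X'$ is a quadratic twist of $X$. Both have only nodal singular fibres, so the twist is unramified and is given by a character $\chi:H_1(C,\mathbb Z)\to\{\pm1\}$.

By (∗), every matching arc of $X$ is matching for $X'$. So both $V$ and $V\otimes\chi$ have trivial monodromy along its curve $\gamma$, and $\chi(\gamma)=1$. These curves generate $H_1(C,\mathbb Z)$, so $\chi=1$.

The two transported surfaces thus coincide in $\mathcal H$. Since $f$ is the identity, they were transported along the same path in $U$. So the original surfaces coincide too. ∎

## 5. Proofs of Theorem A and Corollary D

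*Proof of Theorem A.* By semisimplicity, $H(X)\cong H(X')$. The Hodge numbers show that $X'$ has type $(g,d)$.

By Corollary 3.2, $H(X')$ has only scalar endomorphisms. In particular it contains no nonzero Hodge class, so all fibres of $X'$ are irreducible. If $J'$ were constant, the singular fibres would then be cuspidal, and $X'$ would have an equation $y^2=x^3+B$. Its automorphism of order three acts on $H^{2,0}$ by a primitive cube root of unity, which is impossible. Hence $X'\in F_{g,d}$.

The theorem of Cattani, Deligne and Kaplan [CDK] says that the locus of Hodge classes in a polarizable variation over an algebraic base is a countable union of algebraic varieties. Cover $F_{g,d}$ by countably many smooth families, and apply the theorem to $\operatorname{Hom}(H,H')$ over their products. We get countably many varieties, each carrying two families with isomorphic variations, such that every pair with $H(X)\cong H(X')$ occurs.

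By Proposition 4.1 and Noetherian induction, each of these varieties has a finite stratification with the following property. On each stratum, either $X_y\cong X'_y$ for all $y$, or the first family does not dominate $F_{g,d}$. A very general $X$ avoids the images of all strata of the second kind. ∎

*Proof of Corollary D.* Let $X,X'$ be the Jacobians, and let $\mathsf f$ denote the fibre class. For a surface with irreducible fibres, the map $R^1\pi_*\mathbb Z\to R^1\pi_*\mathcal O$ depends only on the Jacobian. So the Leray spectral sequence identifies $(\mathsf f^\perp/\mathsf f)\otimes\mathbb Q$ with $H(X)$. This has no nonzero Hodge class, so $S'$ also has irreducible fibres, and $H(X)\cong H(X')$. By Theorem A we may take $X'=X$. By Corollary 3.2, the isometry acts on $H(X)$ as $\pm1$.

By Lemma 2.1, $J$ does not factor through a nontrivial modular cover. So the monodromy of $X\to C$ is $SL_2(\mathbb Z)$, and $H^2(C,R^1\pi_*\mathbb Z)=0$. Hence there is a class $\sigma\in H^2(S,\mathbb Z)$ with $\sigma\cdot\mathsf f=1$. Also, by Kodaira's classification [FM, Ch. I], $S$ is determined by its torsor class in
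$$H^1(C,R^1\pi_*\mathcal O)/H^1(C,R^1\pi_*\mathbb Z).$$

Up to a universal sign, this class is represented by $\sigma^{0,2}$. To see this, give the smooth line bundle of class $\sigma$ holomorphic structures over the preimages of small discs covering $C$. They have degree one on the fibres, so they define local sections of $S$. The differences of their $\bar\partial$-operators, divided by $2\pi i$, lift the differences of these sections to a Čech cocycle in $R^1\pi_*\mathcal O$. That cocycle represents $\pm\sigma^{0,2}$.

The isometry takes $\sigma$ to a class of the same kind on $S'$. So the two torsor classes agree up to sign, and $S\cong S'$. ∎

## 6. The case $p_g=q=1$

### 6.1. A compact parameter space

For $g=d=1$ we have $L=\mathcal O_C(o)$ for a unique point $o$, and the canonical divisor is the fibre over $o$. The surface is given by
$$w^2=t^3+g_2t+g_3,\qquad y^2=x^3+Ax+B,$$
$$A=a_0+a_2t+a_3w+a_4t^2,\qquad B=b_0+b_2t+b_3w+b_4t^2+b_5tw+b_6t^3.$$
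Its holomorphic two-form is $\omega=\frac{dt}{w}\wedge\frac{dx}{y}$.

The coefficients are unique up to the rescaling $(t,w,x,y)\mapsto(\alpha^2t,\alpha^3w,\beta^2x,\beta^3y)$. So $F_{1,1}$ is birational to the coarse space of the smooth proper stack
$$M=\big[(\mathbb C^2\setminus0)\times(\mathbb C^{10}\setminus0)\,/\,\mathbb G_m^2\big].$$
This is a $\mathbb P(4^4,6^6)$-bundle over $\mathbb P(4,6)$, with generic stabilizer of order two.

Let $h,\xi$ be the divisor classes of the characters $\alpha,\beta$. Then $a_i$ has class $4\xi-ih$, and $b_i$ has class $6\xi-ih$. The product of these ten classes is zero, and $h^2=0$. Put $\kappa=1/(24\cdot4^4\cdot6^6)$ and $\lambda_0=h+\xi$. Then
$$h\xi^9=\kappa,\qquad \xi^{10}=\Big(\frac94+\frac{20}6\Big)\kappa,\qquad \lambda_0^{10}=\frac{187}{12}\,\kappa.\tag{6.1}$$

By Looijenga [Lo] (see also [HU, §1]), the modular forms with trivial character for $O^+(II_{2,10})$ form a polynomial ring. Its generators $f_k$ have weights
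$$k=4,10,12,16,18,22,24,28,30,36,42.$$
So the Baily–Borel compactification is the weighted projective space with these weights. The corresponding stack also has generic stabilizer of order two.

Let $F_k$ be the value of $f_k$ on the period vector of $\omega$. Rescaling multiplies $\omega$ by $(\alpha\beta)^{-1}$, so $F_k$ is a section of $k\lambda_0$ on the simple locus. We show below that it extends to $M$.

For sufficiently divisible $m$, let $\widetilde M$ be the normalized blow-up of the ideal $\mathcal I=(F_k^{m/k})_k$. Write $\mathcal I\mathcal O_{\widetilde M}=\mathcal O(-mE)$, and put $\lambda=\lambda_0-E$. The period map is a morphism on $\widetilde M$, and it pulls $\mathcal O(1)$ back to $\lambda$. Its degree is therefore
$$\deg=\lambda^{10}\prod k=323400\,\lambda^{10}/\kappa.\tag{6.2}$$

### 6.2. The base ideal

Near the cusp of $\mathbb P(4,6)$, write $C=\mathbb C^*/q^{\mathbb Z}$, with coordinate $z$ and with $dt/w$ a constant multiple of $dz/z$. Put $\vartheta=\sum_n(-1)^nq^{n(n-1)/2}z^n$. Then
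$$A=\vartheta^{-4}\sum_nA_nz^n,\qquad B=\vartheta^{-6}\sum_nB_nz^n,\qquad A_{n+4}=q^nA_n,\quad B_{n+6}=q^nB_n.$$
The coefficients $A_0,\dots,A_3,B_0,\dots,B_5$ are linear coordinates on the fibres of $M$, including at $q=0$.

Index these ten coordinates by $i=1,\dots,10$, and attach to them the numbers
$$(m_i)=\Big(0,\tfrac14,\tfrac24,\tfrac34;\ 0,\tfrac16,\tfrac26,\tfrac36,\tfrac46,\tfrac56\Big).$$
For $0\le s\le1$ put
$$\phi_i(s)=\min\big(m_is,\ (1-m_i)(1-s)\big).$$

A *test disc* is a holomorphic map from a disc to $(\mathbb C^2\setminus0)\times(\mathbb C^{10}\setminus0)$ that gives simple surfaces at all parameters $\epsilon\ne0$. Let $v$ denote the order of vanishing at $\epsilon=0$. Let $c_1,\dots,c_{10}$ be the numbers $v(A_n)/4$ and $v(B_n)/6$ for our ten coordinates.

**Proposition 6.1.** *The $F_k$ extend holomorphically to $M$. On a test disc, put $e=\min_kv(F_k)/k$. If the base curve at $\epsilon=0$ is smooth, then $e=0$. Otherwise*
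$$e=\max_{0\le s\le1}\ \min_i\ \big(c_i+v(q)\,\phi_i(s)\big).\tag{6.3}$$

*Proof.* By Borel's theorem [Bo], the period map of the punctured disc extends to the Baily–Borel compactification. The Hodge norm of a local generator of a power of the modular line bundle, and its inverse, grow at most like a power of a logarithm [Mu, §3]. Consequently
$$\max_k|F_k|^{1/k}=\|\omega\|^{-1}\,|\epsilon|^{o(1)}.$$
It suffices to show that $\|\omega\|=|\epsilon|^{-e+o(1)}$ for the asserted value of $e$. Indeed, that value is nonnegative, so each $F_k$ then extends on every test disc. It therefore extends across the general points of all boundary divisors, and then everywhere by Hartogs' theorem. Both sides of the estimate are compatible with ramified base change.

The area of $y^2=x^3+Ax+B$ with respect to $dx/y$ is homogeneous of weight $-2$ in $(A,B)$, and grows logarithmically at $J=\infty$. Thus
$$\|\omega\|^2\asymp\int_C\frac{1+\log^+|J|}{\max(|A|^{1/4},|B|^{1/6})^2}\ \Big|\frac{dt}{w}\Big|^2 .$$

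After base change, choose a regular semistable model of $C$ on which $J$ is a morphism, and on which the distinct points among $o$ and the zeros of $A,B,\Delta$ extend to disjoint sections. Locally, the integrand is then comparable to a monomial in the equations of the components $\Gamma$ of the special fibre, apart from logarithmic factors and a zero along $o$. Integrating in these charts gives $\|\omega\|=|\epsilon|^{-e'+o(1)}$, where
$$e'=\max_\Gamma\Big(\min\big(\tfrac14v_\Gamma(A),\tfrac16v_\Gamma(B)\big)-v_\Gamma(dt/w)\Big).$$
Here $dt/w$ is regarded as a section of the relative dualizing sheaf.

Our model is obtained from the minimal regular model by successively blowing up smooth points of special fibres. Compare a new component with the one on which its centre lies. The order of $dt/w$ rises by $1$. The orders of $A$ and $B$ rise by at most $4$ and $6$, since these functions have at most $4$ and $6$ zeros on $C$. So the maximum is attained on the minimal model, where $v_\Gamma(dt/w)=0$.

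If the minimal model is smooth, then $e'=0$, since $A$ and $B$ do not both vanish identically at $\epsilon=0$.

Otherwise its special fibre is a cycle. The components correspond to the $s\in[0,1]$ with $s\,v(q)\in\mathbb Z$, and their valuations are
$$v_s\Big(\sum_n C_nz^n\Big)=\min_n\big(v(C_n)+ns\,v(q)\big).$$
We have $v_s(\vartheta)=0$. For $0\le j\le3$, the minimum over the terms $A_nz^n$ with $n\equiv j \pmod 4$ occurs at $n=j$ or $n=j-4$. It equals
$$v(A_j)+v(q)\min\big(js,\ (4-j)(1-s)\big).$$
The same holds for $B$, with $6$ in place of $4$. The maximum in (6.3) is attained at a rational $s$, which corresponds to a component after a further base change. So $e'$ is given by (6.3). ∎

### 6.3. Reduction to volumes

Let $\mathbf S$ be the simplex of vectors $p\in\mathbb R_{\ge0}^{10}$ with $\sum p_i=1$. Write $\mathbb E$ and $\Pr$ for expectation and probability in its uniform measure. Put
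$$\Phi(p)=\max_{0\le s\le1}\sum_ip_i\phi_i(s).$$
For almost every $p$ this maximum is attained at a unique point $s_p$, and $1-s_p$ is one of the nonzero $m_i$.

**Lemma 6.2.** *We have*
$$\lambda^{10}=\lambda_0^{10}-120\,\kappa\,\mathbb E(\Phi),\qquad \lambda^9E=12\,\kappa\,\mathbb E\big(s_p(1-s_p)\big).$$
*The centres of the exceptional divisors of $\widetilde M\to M$ are coordinate strata in the fibre $q=0$.*

*Proof.* The $\phi_i$ are concave, so the minimax theorem turns (6.3) into
$$e=\min_{p\in\mathbf S}\Big(\sum_ip_ic_i+v(q)\,\Phi(p)\Big).$$
This is the support function of the rational polyhedron $\mathbf Q=\{(p,r):p\in\mathbf S,\ r\ge\Phi(p)\}$.

To a vertex $(p,r)$ of $\mathbf Q$ attach the monomial in which $q$ has exponent $mr$, and the $i$-th coordinate has exponent $mp_i/4$ or $mp_i/6$ according to its weight. The ideal of these monomials has the same order as $\mathcal I$ on every test disc. Hence the two ideals have the same order along every divisor of a common resolution, and so the same normalized blow-up.

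Thus $\widetilde M\to M$ is toric near $q=0$, and is an isomorphism elsewhere. Intersection numbers involving $E$ can be computed on $\mathbb P(4^4,6^6)\times\mathbb P^1_q$. We normalize them by noting that the fibre $q=0$ of $M$ has class $12h$, and so has degree $12\kappa$.

After adding a large multiple $r_0$ of a fibre, the polytopes of $\lambda_0$ and $\lambda$ become $\mathbf S\times[0,r_0]$ and $\mathbf Q\cap\{r\le r_0\}$. The top self-intersection of a nef toric divisor is the normalized volume of its polytope. The two normalized volumes differ by $10!\int_{\mathbf S}\Phi=10\,\mathbb E(\Phi)$. This gives the first formula.

The components of the fibre $q=0$ with nonzero $\lambda^9$-degree correspond to the bounded facets of $\mathbf Q$. These lie over the regions $\{s_p=s\}$. Counted with its multiplicity in the fibre, such a component has degree $12\kappa\Pr(s_p=s)$.

Normalize its valuation by $v(q)=1$ and $\min_i c_i=0$. Since $\max_i\phi_i(s)=s(1-s)$, it has $c_i=s(1-s)-\phi_i(s)$, and therefore $e=s(1-s)$. So its coefficient in $E$ is $s(1-s)$ times its multiplicity in the fibre. This gives the second formula. ∎

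### 6.4. Proof of Theorem B

Put $\mu_s(p)=\sum_ip_i\phi_i'(s)$, and write $x_+=\max(x,0)$. By concavity,
$$\Phi(p)=\sum_ip_i\phi_i(\tfrac12)+\int_{1/2}^1(\mu_s)_+\,ds+\int_0^{1/2}(-\mu_s)_+\,ds.$$
The substitution $s\mapsto1-s$ permutes the $\phi_i$, so the two integrals have the same expectation. Also $\sum_i\phi_i(\frac12)=\frac54$.

Put $y_i=12\phi_i'(s)$. For $s>\frac12$ the positive $y_i$ are distinct. The Hermite–Genocchi formula says that $\mathbb E\,\psi^{(9)}(\sum p_iy_i)$ is $9!$ times the divided difference of $\psi$ at $y_1,\dots,y_{10}$. Taking $\psi=y_+^{10}$ and $\psi=y_+^9$ gives
$$120\,\mathbb E(\mu_s)_+=T_{10},\qquad \Pr(\mu_s>0)=T_9,\qquad\text{where}\quad T_l=\sum_{y_i>0}\frac{y_i^{\,l}}{\prod_{j\ne i}(y_i-y_j)}.$$
For $s>\frac56$ no $y_i$ is positive. The other intervals give the following values.

| $s$ | $(y_i)$ | $T_{10}$ | $T_9$ |
|---|---|---|---|
| $(\frac12,\frac23)$ | $-6,-3,0,3;\ -6,-4,-2,0,2,4$ | $\frac{512}{525}-\frac{27}{70}+\frac1{60}=\frac{1273}{2100}$ | $\frac{173}{1400}$ |
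| $(\frac23,\frac34)$ | $-6,-3,0,3;\ -8,-6,-4,-2,0,2$ | $\frac{27}{770}-\frac1{300}=\frac{733}{23100}$ | $\frac{463}{46200}$ |
| $(\frac34,\frac56)$ | $-9,-6,-3,0;\ -8,-6,-4,-2,0,2$ | $\frac1{3300}$ | $\frac1{6600}$ |

Therefore
$$120\,\mathbb E(\Phi)=15+2\Big(\frac16\cdot\frac{1273}{2100}+\frac1{12}\cdot\frac{733}{23100}+\frac1{12}\cdot\frac1{3300}\Big)=15+\frac{1597}{7700}.$$
By (6.1) and Lemma 6.2,
$$\frac{\lambda^{10}}{\kappa}=\frac{187}{12}-15-\frac{1597}{7700}=\frac{2171}{5775}.$$
By (6.2), the degree is $323400\cdot\frac{2171}{5775}=56\cdot2171=121576$. ∎

*Remark.* As a check, apply the same computation to the six coordinates $B_n$ alone. It gives $\frac{28}3-\frac{28}3=0$. This agrees with the observation in [EGW] that the six-dimensional family $A=0$ maps to a five-dimensional ball quotient.

### 6.5. Proof of Theorem C

A self-map as in the theorem would take a general level set of the $j$-invariant of the base birationally onto a level set of the $j$-invariant of the canonical fibre. Since it preserves periods, the closures of these two divisors in $\widetilde M$ would have the same $\lambda^9$-degree.

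The first divisor has class $12h$, and $\lambda^9h=\kappa$.

The second is a general member of the pencil spanned by $a_4^3$ and $b_6^2$, of class $12(\xi-h)$. At $q=0$, the coefficients $a_4$ and $b_6$ are nonzero multiples of $2A_0+A_1+A_2+A_3$ and $2B_0+B_1+\dots+B_5$. They do not both vanish identically on any coordinate stratum. By Lemma 6.2, the strict transform of a general member therefore still has class $12(\xi-h)$.

We have $\Pr(s_p>s)=\Pr(\mu_s>0)$. The last column of the table and the symmetry $s\mapsto1-s$ give
$$\mathbb E\big(s_p-\tfrac12\big)^2=\frac2{144}\Big(4\cdot\frac{173}{1400}+5\cdot\frac{463}{46200}+7\cdot\frac1{6600}\Big)=\frac1{132}.$$
Hence $\lambda^9E=12\big(\frac14-\frac1{132}\big)\kappa=\frac{32}{11}\kappa$. Since $\xi-h=\lambda+E-2h$,
$$\lambda^9(\xi-h)=\Big(\frac{2171}{5775}+\frac{32}{11}-2\Big)\kappa=\frac{7421}{5775}\,\kappa\ne\kappa .$$
The two degrees differ, so no such self-map exists. ∎
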